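\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Si}{\Sigma}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\wt}{\varpi}
\newcommand{\hw}{\hat\varpi}
\newcommand{\ls}{\lesssim}
\newcommand{\del}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
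\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ind}{\operatorname{Ind}}

\title{\textbf{Stretched exponential growth of the number of minimal hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
The Almgren--Pitts and the Allen--Cahn min-max theories have the same widths, and for a bumpy metric the widths account for one minimal hypersurface of each Morse index. We show that there are far more. If $(M^{n+1},g)$ is closed, bumpy and of positive Ricci curvature, $4\le n+1\le 7$, then for all large $p$ it contains at least $\exp(p^{\alpha})$ connected, embedded minimal hypersurfaces of index at most $p$, where $\alpha>0$ depends only on $n$. Their areas are bounded independently of $p$. The same lower bound follows for the number of solutions of the Allen--Cahn equation. The proof doubles a minimal hypersurface twice and applies Morse theory to the positions of the necks.
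\end{abstract}

\section{Introduction}

Since minimal hypersurfaces are critical points of the area, one may hope to find them and to count them by Morse theory. The min-max method of Almgren \cite{Alm}, with the regularity theory of Pitts \cite{Pit} and Schoen--Simon \cite{SS}, gives a closed, embedded minimal hypersurface in every closed Riemannian manifold $(M^{n+1},g)$ with $3\le n+1\le 7$. In fact there are infinitely many. Marques and Neves \cite{MN1} proved this for positive Ricci curvature, and Song \cite{Son} proved it in general.

A metric is \emph{bumpy} if no closed, immersed minimal hypersurface has a non-trivial Jacobi field. Such metrics are generic \cite{Whi}, and for them the theory is more precise. By Zhou \cite{Zho} and Marques--Neves \cite{MN2}, the $p$-th number $\omega_p$ in the volume spectrum is the area of a minimal hypersurface of index $p$. Marques, Montezuma and Neves \cite{MMN} proved the strong Morse inequalities for the area. The space of mod $2$ cycles has the homology of $\mathbb{RP}^{\infty}$, so its topology forces one critical point of each index.

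Guaraco \cite{Gua} and Gaspar--Guaraco \cite{GG} built a second min-max theory on the Allen--Cahn energy
\[
E_\ve(u)=\int_M \ve\frac{|\nabla u|^2}{2}+\frac{W(u)}{\ve},\qquad W(u)=\tfrac14(1-u^2)^2 .
\]
Dey \cite{Dey} showed that, as $\ve\to0$, its normalized widths converge to the Almgren--Pitts widths. He also showed that every minimal hypersurface which it produces is an Almgren--Pitts min-max hypersurface. So the second theory does not enlarge the supply.

In this article we ask what part of the set of all minimal hypersurfaces is seen by the common spectrum of the two theories. Let $\bN(p,a)$ be the number of closed, connected, embedded, two-sided minimal hypersurfaces in $(M,g)$ with index at most $p$ and area less than $a$. For a bumpy metric, $n+1\le7$ and $a<\infty$, this number is finite by Sharp's compactness theorem \cite{Sha}. Together with Frankel's theorem \cite{Fra}, which gives connectedness, min-max theory yields the following bound.

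\begin{thm}[\cite{MN2,Zho}]\label{thm known}
Let $(M^{n+1},g)$ be closed and bumpy with $\Ric>0$, $3\le n+1\le7$. Then $\bN(p,\infty)\ge p$ for every $p$.
\end{thm}

Since $\omega_p$ grows like $p^{1/(n+1)}$ \cite{LMN}, only finitely many of these hypersurfaces have area below a given $a$.

Other minimal hypersurfaces come from the doubling method of Kapouleas \cite{KY,Kap,KM1}, in which two copies of a minimal hypersurface are joined by many small catenoidal necks. In the round $S^3$, Wiygul \cite{Wiy} joined more than two copies, and Kapouleas and McGrath \cite{KM2} obtained a lower bound for the number of minimal surfaces which is quadratic in the genus. Kapouleas and Zou \cite{KZ} doubled the equator of the round $S^4$. Chu and Stern \cite{CS} did without symmetry in dimension three. They doubled every two-sided minimal surface of index one in a generic $3$-manifold by minimizing a Coulomb energy of the necks. They also proposed to extend this to higher dimensions and to use Morse theory on the configuration space of the necks. For general bumpy metrics in dimension at least four we know of no superlinear lower bound for $\bN(p,\infty)$ in the literature. Our main theorem gives one which exceeds every power of $p$, even at bounded area.

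\begin{thm}\label{thm main}
Let $(M^{n+1},g)$ be closed and bumpy with $\Ric>0$, $4\le n+1\le 7$. For every $a>4\omega_1$ and all sufficiently large $p$,
\[
\bN(p,a)\ge \exp(p^{\alpha}),
\]
where $\alpha>0$ depends only on $n$.
\end{thm}

Theorem \ref{thm main} follows by applying the next theorem to the hypersurface which realizes $\omega_1$. Here there is no upper bound on the dimension.

\begin{thm}\label{thm precise}
For each $n\ge3$ there is $\alpha>0$ with the following property. Let $(M^{n+1},g)$ be closed and bumpy. Let $\Si$ be a closed, connected, embedded, two-sided minimal hypersurface, and suppose that $\Ric>0$ at the points of $\Si$. Then for all large $p$ there are at least $\exp(p^\alpha)$ closed, connected, embedded, separating minimal hypersurfaces of index at most $p$, all diffeomorphic to one another. As $p\to\infty$ they converge uniformly, as varifolds, to $\Si$ with multiplicity four.
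\end{thm}

The same growth holds for the Allen--Cahn equation. Put $2\sigma=\int_{-1}^1\sqrt{2W}$.

\begin{cor}\label{cor AC}
Let $(M,g)$ and $a$ be as in Theorem \ref{thm main}. For every large $p$ and all $\ve<\ve(p)$, the functional $E_\ve$ has at least $\exp(p^\alpha)$ critical points with index at most $p$ and energy less than $2\sigma a$.
\end{cor}

To see this, let $S$ be a non-degenerate, separating, embedded minimal hypersurface. Pacard and Ritor\'e \cite{PR} construct, for all small $\ve$, critical points $u_\ve$ which converge to $S$ with multiplicity one and satisfy $E_\ve(u_\ve)\to2\sigma\cH^n(S)$. Under convergence with multiplicity one, index plus nullity is upper semicontinuous \cite[Theorem 5.11]{CM}. Hence $\Ind(u_\ve)\le\Ind(S)$ for small $\ve$. We apply this to the hypersurfaces of Theorem \ref{thm precise}.

We now describe the proof of Theorem \ref{thm precise}. In Section 3 we attach to each well distributed finite set $X\subset\Si$ a doubling $\Si_X$ with necks at $X$. It is minimal up to finitely many Lagrange multipliers. Instead of expanding the total area of $\Si_X$, we compute how the area changes when one neck is added. Moving one neck at a time, we then show that the sets $X$ which nearly maximize a renormalized area form a compact family. Comparisons of this kind are familiar for Coulomb gases; see for example \cite{LRY}. The Coulomb picture and the choice of the doubling of largest area are taken from \cite{CS}.

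All the constants in Section 3 are polynomial in the geometry of $\Si$. This allows us, in Section 4, to double a second time with polynomially many necks. A necks' worth of new topology has been created by each neck of the first doubling, and the necks of the second doubling can travel around it at almost no cost. The partitions of an integer $I$, equal to half the number of first necks, then give independent homology classes of a compact superlevel set of the area. There are at least $\exp(c\sqrt I)$ of them, and the Morse inequalities finish the proof.

The exponent $\alpha$ which we obtain is small, and we do not know whether $\bN(p,a)$ grows exponentially in this setting. The proof uses that the catenoid has bounded height, so it does not cover $n=2$.

\section{Notations and Preliminaries}

\subsection{Notations}
Throughout, $n\ge3$.

\medskip
\begin{tabular}{ll}
$\cH^n$ & the $n$-dimensional Hausdorff measure\\
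$\nu,\ A,\ H$ & unit normal, second fundamental form and mean curvature; the\\
& first variation of area with normal speed $v$ is $\int Hv$\\
$V_S,\ L_S$ & $|A|^2+\Ric(\nu,\nu)$, and the Jacobi operator $\Delta_S+V_S$ of $S$\\
$d,\ d_x,\ B(x,t)$ & the distance in $\Si$, the distance from $x$, and a geodesic ball in $\Si$\\
$|X|$ & the number of points of a finite set $X$\\
$\Gamma$ & the fundamental solution $c_n|\xi|^{2-n}$ of $-\Delta$ in $\R^n$\\
$\chi$ & a fixed cut-off, $0\le\chi\le1$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac13,\infty)$
\end{tabular}

\subsection{The catenoid}
We normalize the catenoid $\cC\subset\R^n\times\R$ so that its ends are asymptotic to the planes $z=\pm1$; see \cite{FP}. There are $a_0,q>0$ such that
\[
\cC=\{(\xi,z):|\xi|\ge a_0,\ |z|=h(|\xi|)\},\qquad h(a_0)=0,\qquad h=1-q\Gamma+O(|\xi|^{4-3n}).
\]
The normal $\nu=(\nu',\nu_z)$ points upwards on the upper end. Dilation, vertical translation and horizontal translations give the Jacobi fields
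\begin{equation}\label{eq fields}
Z^+=1-(n-1)q\Gamma+O(|\xi|^{2-2n}),\qquad Z^-=\nu_z=\pm1+O(|\xi|^{2-2n}),\qquad \nu'=O(|\xi|^{1-n}).
\end{equation}
All these expansions may be differentiated.

We fix a smooth $O(n)$-equivariant map $F:\R^n\times\R\to\R^n$, supported in $\{|\xi|\le2a_0,\ |z|\le1\}$, such that $F=0$ and $\del_\nu F=\chi_0\nu'$ on $\cC$. Here $\chi_0\ge0$ is rotationally symmetric and is normalized by
\begin{equation}\label{eq F}
\int_\cC\del_\xi F=\int_\cC\chi_0\,\nu'\otimes\nu'=\mathrm{Id}.
\end{equation}
The condition $\int F=0$ will fix the position of a neck.

\begin{lem}\label{lem catenoid}
Let $R$ be a function on $\cC$ whose $C^{0,1/2}$ norm on the unit ball about each point $(\xi,z)$ is at most $|\xi|^{-n}$. Let $v\in\R^n$, $|v|\le1$. Then there are a function $\psi$ and a vector $\tau\in\R^n$, $|\tau|\le C$, such that
\[
-L_\cC\psi+\tau\cdot\del_\nu F=R,\qquad \int_\cC\psi\,\del_\nu F=v .
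\]
For $j\le2$, the $C^{0,1/2}$ norm of $\nabla^j\psi$ on the same ball is at most $C|\xi|^{2-n-j}\log(2+|\xi|)$.
\end{lem}

\begin{proof}
The Jacobi fields which decay on both ends are spanned by the components of $\nu'$. Indeed, separate variables. In degree $0$ the solutions are spanned by $Z^\pm$, and none decays. In degree $1$ the decaying radial solution is unique up to a factor and does not vanish. Comparison with it excludes the higher degrees.

The Laplacian of $\cC$ is an isomorphism from the weighted space $W^{2,p}$ of functions of order $|\xi|^{-1/2}$ onto the corresponding weighted $L^p$ space \cite{Bar}; we take $p>2n$. The operator $L_\cC$ is a compact perturbation of it. So its range consists of the functions orthogonal to $\nu'$. By \eqref{eq F} we can choose $\tau$ so that $R-\tau\cdot\del_\nu F$ is in the range. We solve, and add an element of the kernel to obtain the value $v$.

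Schauder estimates bound $\psi$ in $C^{2,1/2}$ on unit balls. On each end, the coefficients of $L_\cC-\Delta_{\R^n}$ are $O(|\xi|^{2-2n})$. Thus $\Delta_{\R^n}\psi=O(|\xi|^{-n})$ in $C^{0,1/2}$ on unit balls. Writing a cut-off of $\psi$ as a Newtonian potential gives the stated decay.
\end{proof}

\subsection{Bases and parameters}
The hypersurface which we double the second time is non-degenerate only modulo constraints. This is the reason for the map $f$ in the next definition.

\begin{defn}\label{def base}
Let $\La\ge2$. A \emph{$\La$-base} is a triple $(g,\Si,f)$. Here $g$ is a metric on $M$, $\Si$ is a closed, connected, embedded, two-sided minimal hypersurface, and $f$ is a smooth map from $M$ to a Euclidean space $\R^J$, $J\ge0$, with $\int_\Si f=0$. Writing $V=V_\Si$ and $L=L_\Si$, we require the following.
\begin{itemize}
\item[(B1)] $J$, $\cH^n(\Si)$, and the $C^{20}$ norms of $f$, $A$ and the curvature tensor are at most $\La$. The injectivity radii of $M$ and $\Si$ and the normal injectivity radius of $\Si$ are at least $1/\La$.
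\item[(B2)] $V\ge1/\La$.
\item[(B3)] The self-adjoint operator $\cB(v,b)=\big(-Lv+b\cdot\del_\nu f,\ \int_\Si v\,\del_\nu f\big)$ on $L^2(\Si)\oplus\R^J$ has no spectrum in $(-1/\La,1/\La)$.
\end{itemize}
\end{defn}

The size of the necks will be a small number $r$. We put
\begin{gather*}
K=r^{-1/(100n^2)},\qquad \rho=Kr,\qquad \mu=qr^{n-2},\qquad \ga=K^{2-n},\\
\eta=K^{-1/(7n^2)},\qquad \theta=\eta^{1/16},\qquad \ell=\theta^4,\qquad t_1=r^{1/(10n)} .
\end{gather*}
Thus $\rho$ will be the least distance between necks, $\mu$ the flux of a neck, and $\ga$ the order of its potential at distance $\rho$. We note that $t_1^{1/2}\le\theta\ga$ and $\ga\le\eta^{7n^2}$.

We write $P_1\ls P_2$ if $P_1\le(\La\log\frac1r)^{C}P_2$ with $C=C(n)$, and $P_1=O(P_2)$ if $|P_1|\ls P_2$. We always assume
\begin{equation}\label{eq standing}
\La\le r^{-\de_0},\qquad r\le r_0 .
\end{equation}
Here $\de_0,r_0>0$ depend only on $n$. They are so small that the factors hidden in $\ls$ are negligible against each of the finitely many positive powers of $r$ which occur below.

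\subsection{The Green's function}
Let $P=-\Delta+(n-2)V$ on $\Si$. By (B2) it has a positive, symmetric Green's function $G$. We also write $G$ for the operator $P^{-1}$, so that $GV=1/(n-2)$. The usual parametrix construction and the bound $P\ge1/\La$ give, for $j\le5$,
\begin{equation}\label{eq green}
|\nabla^jG(x,\cdot)|\ls d_x^{2-n-j},\qquad |\nabla^j(G(x,\cdot)-\Gamma(d_x))|\ls d_x^{3-n-j}\ \text{ on }B\big(x,\tfrac{1}{2\La}\big).
\end{equation}
For $x\in\Si$ we define
\[
\chi_x=\chi(d_x/\rho),\qquad k_x=\mu(1-\chi_x)G(x,\cdot),\qquad m_x=Pk_x .
\]
Then $0\le k_x\ls\ga$ and $k_x(x)=0$. The function $m_x$ is supported in $\{\rho/4\le d_x\le\rho/3\}$, and $|\nabla^jm_x|\ls\mu\rho^{-n-j}$ for $j\le3$. For every $v\in C^2(\Si)$,
\begin{equation}\label{eq mean value}
\int_\Si m_xv=\mu v(x)-\mu\int_\Si\chi_xG(x,\cdot)\,Pv .
\end{equation}

\section{Doubling with polynomial bounds}
In this section we fix a $\La$-base $(g,\Si,f)$ and a number $r$ which satisfies \eqref{eq standing}.

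\subsection{The potential of a configuration}
A \emph{configuration} is a finite set $X\subset\Si$ whose points are at mutual distance greater than $9\rho/10$. We put
\[
U_X=\sum_{x\in X}k_x-\frac1{n-2},\qquad m[v]=\sum_{x\in X}v(x)m_x,\qquad m=m[1],\qquad s_X=\|U_X\|_\infty+\ga .
\]
Thus $PU_X=m-V$, and $U_X(x)=U_{X\setminus\{x\}}(x)$ for $x\in X$. Moreover
\begin{equation}\label{eq number}
(n-2)\int_\Si VU_X=\mu|X|\big(1+O(\rho^2)\big)-\int_\Si V .
\end{equation}
We call $X$ \emph{tame} if $\|U_X\|_\infty<2\eta$. This is an open condition.

\begin{lem}\label{lem average}
Let $X$ be a configuration with $U_X\ls1$, and let $x\in\Si$. There is $c=c(n)>0$ such that, for $t_1\le t\le1/\La$,
\begin{equation}\label{eq average}
\frac{1}{\cH^n(B(x,t))}\int_{B(x,t)}U_X\ \le\ U_X(x)-\frac12\sum_{y\in X\cap B(x,ct)}k_y(x)+O(t^{1/2}).
\end{equation}
Moreover, there is $x'\in B(x,t_1)$ with $d(x',X)\ge\rho$ such that $U_X(x')$ is bounded by the right-hand side of \eqref{eq average} with $t=t_1$.
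\end{lem}

\begin{proof}
By \eqref{eq number}, $\mu|X|\ls1$. Together with \eqref{eq green} and $U_X\ls1$ this gives
\begin{equation}\label{eq kato}
\mu\sum_{y\in X}(\rho+d(x,y))^{2-n}\ls1 .
\end{equation}
Every term in \eqref{eq average} is $O(1)$, so we may assume that $t$ is less than a large negative power of $\La$. Let $y\in X$, let $d=d(x,y)$, and let $\bar k_y$ be the average of $k_y$ over $B(x,t)$. There are four cases.
\begin{itemize}
\item If $d\le\rho/3$, then $\bar k_y\ls\mu t^{2-n}\le t^{1/2}$. There is at most one such $y$.
\item If $\rho/3<d<ct$, then $\bar k_y\le C(n)\mu t^{2-n}\le\frac12k_y(x)$, provided $c$ is small.
\item If $ct\le d\le t^{1/2}$, we use \eqref{eq green} in normal coordinates at $x$. Since $\Gamma$ is superharmonic, $\bar k_y\le k_y(x)+O(t^{1/2}\mu d^{2-n})$.
\item If $d>t^{1/2}$, the same inequality follows from the gradient bound in \eqref{eq green}.
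\end{itemize}
Summing and using \eqref{eq kato}, we get \eqref{eq average}. The balls $B(y,\rho)$, $y\in X$, have total measure $\ls r^2K^n\le t_1^{n+1}$. Leaving them out changes the average over $B(x,t_1)$ by $O(t_1)$. This gives $x'$.
\end{proof}

\begin{lem}\label{lem max}
Let $X$ be a configuration, $0\le\de\le1$, $U_X\ge-\de$ on $\Si$ and $U_X\le\de$ on $X$. Then $\|U_X\|_\infty\ls\de+\ga$.
\end{lem}

\begin{proof}
Outside the balls $\overline B(x,\rho/3)$, $x\in X$, we have $\Delta U_X=(n-2)VU_X+V$. So a positive maximum of $U_X$ is attained in one of these balls. On $B(x,\rho/2)$ the function $v=U_{X\setminus\{x\}}+\de+\sup k_x$ is non-negative, and $Pv=O(1)$. By Harnack's inequality, $v\ls v(x)+\rho^2\ls\de+\ga$ on $\overline B(x,\rho/3)$.
\end{proof}

For a tame $X$ we introduce the weights
\[
\wt=1+\mu\sum_{x\in X}(r+d_x)^{-n},\qquad \hw=1+\mu\sum_{x\in X}(\rho+d_x)^{-n}.
\]
Since the points of $X$ are separated, $\hw\ls\mu\rho^{-n}$ and $\wt\ls r^{-2}$. Also $\wt\ls\mu(r+d_x)^{-n}$ on $B(x,\rho/2)$ for $x\in X$. For a tensor $\psi$, let $\psi^*(y)$ be its scale-invariant $C^{0,1/2}$ norm on the ball of radius $r$ about $y$, that is, the supremum plus $r^{1/2}$ times the H\"older seminorm. We say that a function $v$ on $\Si$ is \emph{regular} if
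\[
|v|\ls1,\qquad(\nabla v)^*\ls\hw^{1/2},\qquad(\nabla^2v)^*\ls\hw .
\]
In that case $[v]:=\sup\big(r(\nabla v)^*+r^2(\nabla^2v)^*\big)\ls K^{-1}$.

\begin{lem}\label{lem weights}
Let $X$ be tame.
\begin{itemize}
\item[(i)] For $x\in\Si$ and $t\ge\eta^2$,
\[
\int_{B(x,t)}d_x^{2-n}\hw+\int_{B(x,t)}(\rho+d_x)^{2-n}\wt\ \ls\ t^{1/2}.
\]
\item[(ii)] If $|\psi|\ls\hw$, then $|G\psi|\ls1$ and $|\nabla G\psi|\ls\hw^{1/2}$, and the oscillation of $G\psi$ on any ball of radius $2\ell$ is $\ls\theta$. If $\psi^*\ls\hw$, then $G\psi$ is regular.
\end{itemize}
\end{lem}

\begin{proof}
By \eqref{eq average}, \eqref{eq kato} and tameness, for all $t\ge\eta^2$,
\[
\mu\sum_{y\in X\cap B(x,t)}(\rho+d(x,y))^{2-n}\ls\ga+\eta+t^{1/2}\ls t^{1/2}.
\]
A point $y\in X$ at distance $d\le2t$ from $x$ contributes $\ls\mu(\rho+d)^{2-n}$ to the integrals in (i). A point with $d>2t$ contributes $\ls(t/d)^2\mu d^{2-n}$. Summing over dyadic annuli gives (i). In particular $|G\psi|\ls1$.

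By the Cauchy--Schwarz inequality and \eqref{eq kato},
\[
|\nabla G\psi|\ls1+\mu\sum_{y\in X}(\rho+d_y)^{1-n}\ls\hw^{1/2}.
\]
For the oscillation near $x$, split $\psi$ at distance $\theta^2$ from $x$. The near part contributes $\ls\theta$ by (i). The far part contributes $\ls\ell/\theta^2$ by \eqref{eq green}.

For the second derivatives, split $\psi$ at distance $4r$ from $x$. Schauder estimates for the near part and \eqref{eq green} for the far part give
\[
(\nabla^2G\psi)^*(x)\ls\hw(x)+\int_\Si(r+d_x)^{-n}\hw\ls\hw(x).\qedhere
\]
\end{proof}

A neck adjusts its size to the distance between the two sheets. To first order this is described by the operator
\[
T_Xv=(n-1)G\big(m[v]-Vv\big)\qquad\text{on }C^0(\Si).
\]

\begin{lem}\label{lem T}
Let $X$ be tame and $T=T_X$.
\begin{itemize}
\item[(i)] $\|Tv\|_\infty\ls\|v\|_\infty$, and the oscillation of $Tv$ on any ball of radius $2\ell$ is $\ls\theta\|v\|_\infty$.
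\item[(ii)] If $|\nabla^jv|\ls s\ell^{-j}$ for $j\le2$, then $\|Tv\|_\infty\ls\theta s$.
\item[(iii)] If $|v|\le\de$ on $X$ and outside a set of measure at most $r$, then $\|Tv\|_\infty\ls\de+\theta\|v\|_\infty$.
\item[(iv)] $1+T$ is invertible, and $\|(1+T)^{-1}\|\ls1$.
\end{itemize}
\end{lem}

\begin{proof}
Items (i) and (iii) follow from Lemma \ref{lem weights} and \eqref{eq green}. In (ii) we have $m[v]-Vv=v\,PU_X+O(s\rho\ell^{-1}\hw)$. Integration by parts gives
\[
G(v\,PU_X)(x)=v(x)U_X(x)-\int_\Si U_X\big(2\nabla G(x,\cdot)\cdot\nabla v+G(x,\cdot)\Delta v\big)=O(\eta s\ell^{-2}),
\]
and $\eta\ell^{-2}=\theta^8$. By (i), $Tv$ differs by $O(\theta\|v\|_\infty)$ from its mollification at scale $\ell$. Hence (i) and (ii) give $\|T^2\|\ls\theta$, which implies (iv).
\end{proof}

We define $u_X=(1+T_X)^{-1}U_X$. It solves
\begin{equation}\label{eq u}
-Lu_X+(n-1)m[u_X]=m-V .
\end{equation}
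By Lemma \ref{lem weights} it is regular. We have $\|u_X\|_\infty\ls s_X$, and interior estimates for \eqref{eq u} at scale $\rho$ give $[u_X]\ls s_X/K$. Since $u_X-U_X=-T_Xu_X=-(1+T_X)^{-1}T_XU_X$,
\begin{equation}\label{eq u-U}
\operatorname*{osc}_{B(x,2\ell)}(u_X-U_X)\ls\theta s_X,\qquad\|u_X-U_X\|_\infty\ls\|T_XU_X\|_\infty .
\end{equation}

\subsection{The initial hypersurface}
Let $X$ be tame. In Fermi coordinates $(y,z)\in\Si\times\R$ we define
\[
S=S_X=\Big\{(y,z):d(y,X)\ge a_0r,\ \ |z|=r+r\sum_{x\in X}\chi_x(y)\big(h(d_x(y)/r)-1\big)\Big\}.
\]
This is a smooth, closed, connected, embedded hypersurface. It bounds a thin slab with holes, and we let $\nu$ point out of the slab. We regard functions on $\Si$ as functions on $S$ by means of the projection $(y,z)\mapsto y$. In an identity between functions on $S$, the symbol $O(\cdot)$ refers to the starred norm.

For $x\in X$ we use the chart $(\xi,z)\mapsto(\exp_x(r\xi),rz)$, with $|\xi|\le K$ and $|z|\le2$. Over $B(x,\rho/4)$ it identifies $S$ with $\cC$. Over the rest of $B(x,\rho/2)$ we identify the two by vertical projection. The chart also turns $F$ into a map $F_x:M\to T_x\Si$, which vanishes on $S$.

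In this chart $r^{-2}g$ differs from the Euclidean metric by $O(r)$ in $C^6$. So replacing it by the Euclidean metric changes $H/r$ by $O(r^{-1})$. The same holds for $L_S\psi$ if $\psi$ is bounded in $C^{2,1/2}$ at scale $r$. Such errors are negligible, because
\begin{equation}\label{eq flat}
r^{-1}\ls K^{-n}\mu\rho^{-n}\ls K^{-n}\wt\qquad\text{on }B(x,\rho).
\end{equation}

For a function $v$ on $\Si$ we define two extensions to $S$:
\[
E^+v=v+\sum_{x\in X}v(x)\chi_x(Z^+-1),\qquad E^-v=\Big(\operatorname{sgn}z+\sum_{x\in X}\chi_x(Z^--\operatorname{sgn}z)\Big)v .
\]

\begin{lem}\label{lem initial}
On $S$ we have
\begin{equation}\label{eq initial}
A=O(1+r\wt),\qquad\nabla A=O(\wt),\qquad H/r=m-V+O(K^{-n}\wt).
\end{equation}
If $v$ is regular, then
\begin{align*}
-L_SE^+v&=-Lv+(n-1)m[v]+O\big(([v]+K^{-n})\wt\big),\\
-L_SE^-v&=-E^-Lv+O\big(([v]+K^{-n})\wt\big),
\end{align*}
and $r^{-1}\int_SE^\pm v\,\del_\nu F_x=O\big(\mu([v]+K^{-n})\big)$ for each $x\in X$.
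\end{lem}

\begin{proof}
Away from the balls $B(x,\rho/3)$, $S$ consists of the level sets $z=\pm r$. There $H/r=-V+O(r)$ and the coefficients of $L_S-L$ are $O(r)$. This proves the lemma in that region.

Over $B(x,\rho/2)$, by \eqref{eq flat} and \eqref{eq green}, we may compute in Euclidean space, drop $V$, and replace $m_x$ by $\mu\Delta(\chi_x\Gamma)$, taken away from $x$. Put $D=r+d_x$. Then
\begin{equation}\label{eq decay}
|\nu'|\ls(r/D)^{n-1},\qquad|\nabla^jA|\ls r^{n-1}D^{-n-j}.
\end{equation}
Over $B(x,\rho/4)$ the functions $H$ and $L_SE^\pm1$ vanish. Over the remaining annulus, the expansions of $h$ and $Z^\pm$ give
\[
H/r=m_x,\qquad-L_SE^+1=(n-1)m_x,\qquad L_SE^-1=0,
\]
each up to $O(K^{-n}\mu\rho^{-n})$. This proves \eqref{eq initial}, and the two formulas when $v$ is constant.

For $\tilde v=v-v(x)$ we have $\Delta_S\tilde v=\Delta v+O(|\nu'|^2|\nabla^2v|+|A||\nabla v|)$. The other terms which arise are $|A|^2\tilde v$ and $\nabla(E^-1)\cdot\nabla v$. By \eqref{eq decay} and $|\tilde v|\le D[v]/r$, all these errors are $O([v]\mu D^{-n})$. The last statement holds because $\int_\cC Z^\pm\chi_0\nu'=0$ by symmetry.
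\end{proof}

\subsection{The constrained equation}
Our unknown is a triple $\Phi=(\vp,\tau,b)$, where $\vp\in C^{2,1/2}(S)$, $\tau=(\tau_x)\in\bigoplus_{x\in X}T_x\Si$ and $b\in\R^J$. Let $S[\vp]$ be the normal graph of $r\vp$ over $S$, and let
\[
\cL(\Phi)=r^{-2}\int_{S[\vp]}\Big(1+\sum_{x\in X}\tau_x\cdot F_x+r\,b\cdot f\Big)\,d\cH^n .
\]
Let $\cN=(\cN_0,(\cN_x)_{x\in X},\cN_f)$ be the gradient of $\cL$, with the first component taken in $L^2(S)$. Thus $\cN_x=r^{-2}\int_{S[\vp]}F_x$ and $\cN_f=r^{-1}\int_{S[\vp]}f$. We use the norms
\begin{align*}
\|\Phi\|&=\sup\big(|\vp|+\wt^{-1/2}(\nabla\vp)^*+\wt^{-1}(\nabla^2\vp)^*\big)+\max|\tau_x|+|b|,\\
|\Phi|&=\sup\big(|\vp|+r(\nabla\vp)^*+r^2(\nabla^2\vp)^*\big)+\max|\tau_x|+|b|,
\end{align*}
which satisfy $|\Phi|\ls\|\Phi\|$. For $R=(R_0,(R_x),R_f)$ we use
\[
\|R\|=\sup\wt^{-1}R_0^*+\mu^{-1}\max|R_x|+|R_f|,\qquad\|R\|_1=\int_S|R_0|+\sum|R_x|+|R_f| .
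\]
The natural pairing satisfies $|\langle R,\Phi\rangle|\le\|R\|_1\|\Phi\|$. We write $\cN(\Phi)=\cN(0)+\cD\Phi+\cQ(\Phi)$, where
\[
\cD\Phi=\Big(-L_S\vp+r^{-1}\sum\tau_x\cdot\del_\nu F_x+b\cdot\del_\nu f,\ \ \Big(r^{-1}\int_S\vp\,\del_\nu F_x\Big)_x,\ \ \int_S\vp\,\del_\nu f\Big).
\]

\begin{lem}\label{lem linear}
$\cD$ is invertible, and $\|\cD^{-1}R\|\ls\|R\|$.
\end{lem}

\begin{proof}
The operator $\cD$ is Fredholm of index zero. It therefore suffices to find, for each $R$ with $\|R\|\le1$, a triple $\Phi$ with $\|\Phi\|\ls1$ and $\|\cD\Phi-R\|\ls K^{-1}$.

For $x\in X$ we apply Lemma \ref{lem catenoid} with the data $r^2\chi_xR_0$ and $r^{2-n}R_x$, and obtain $\psi_x$ and $\tau_x$. Put $\vp_1=\sum\chi_x\psi_x$. Then $\|(\vp_1,\tau,0)\|\ls1$. Up to an error of norm $\ls K^{-1}$,
\[
R-\cD(\vp_1,\tau,0)=(R',0,R_f),
\]
where $R'=O(\hw)$ vanishes over the balls $B(x,\rho/4)$. For the last component we have used that the balls $B(x,\rho)$ have total measure $\ls r^2K^n$.

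Write $R'=R^++(\operatorname{sgn}z)R^-$ with functions $R^\pm$ on $\Si$, and set
\[
v^+=(1+T_X)^{-1}GR^+,\qquad(v^-,b)=\cB^{-1}(R^-,\tfrac12R_f).
\]
Then $-Lv^++(n-1)m[v^+]=R^+$, and $v^+$ is regular by Lemmas \ref{lem weights} and \ref{lem T}. Next, $\cB(v^--GR^-,b)$ is $O(1)$ in the supremum norm. So (B3) and elliptic estimates give $|v^-|+|b|\ls1$. Since $Pv^-=R^-+(n-1)Vv^--b\cdot\del_zf$, the function $v^-$ is regular as well.

On $S$ we have $\del_\nu f=E^-(\del_zf|_\Si)+O(K^{-n}\wt)$. Also
\[
\int_S(E^+v^++E^-v^-)\,\del_\nu f=2\int_\Si v^-\del_zf+O(r).
\]
By Lemma \ref{lem initial}, $\Phi=(\vp_1+E^+v^++E^-v^-,\tau,b)$ has the required properties.
\end{proof}

Let $\cO$ be the convex set $\{\Phi:\|\Phi\|<\theta^{-1/4},\ |\Phi|<\theta\}$. For $\Phi\in\cO$ the graph $S[\vp]$ is embedded.

\begin{lem}\label{lem nonlinear}
For $\Phi\in\cO$,
\[
\|\cQ(\Phi)\|\ls(1+\|\Phi\|)^2(|\Phi|+\ga)^2,\qquad\|D\cQ(\Phi)\|\ls(1+\|\Phi\|)^2(|\Phi|+\ga).
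\]
If also $\|\Phi\|\ls1$, then the derivative of $\cN_0$ at $\Phi$ in a direction $(\psi,0,0)$ equals
\begin{equation}\label{eq pointwise}
-\Delta_S\psi+O\Big(\wt\big(\psi^*+r(\nabla\psi)^*+r^2(\nabla^2\psi)^*\big)+r(\nabla^2\psi)^*\Big).
\end{equation}
\end{lem}

\begin{proof}
In Fermi coordinates over $S$, write the metric as $dt^2+g_t$. Let $j$ be the ratio of the area elements of $g_t$ and $g_0$. The $L^2$ gradient of the area of the graph of a function $v$ is
\begin{equation}\label{eq EL}
-\operatorname{div}\Big(\frac{j\,g_t^{-1}dv}{\Theta}\Big)+\Theta\,\del_tj+\frac{j}{2\Theta}(\del_tg_t^{-1})(dv,dv),\qquad\Theta=\sqrt{1+|dv|^2_{g_t}},
\end{equation}
with the coefficients evaluated at $t=v$. For $|t|\le\theta r$, the Riccati equation and \eqref{eq initial} give
\[
\del_tg_t=O(1+r\wt),\qquad\nabla g_t=O(\wt|t|),\qquad\del_t\log j=H-V_St+O(\wt t^2/r).
\]
Put $v=r\vp$ and divide by $r$. We obtain $H/r-L_S\vp$ plus terms of the types
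\[
(r+r^2\wt)\,\vp\nabla^2\vp,\quad(r+r^2\wt)(\nabla\vp)^2,\quad r^2(\nabla\vp)^2\nabla^2\vp,\quad r\wt\,\vp\nabla\vp,\quad\wt\vp^2,\quad H^2\vp .
\]
Their coefficients are smooth functions of $(\vp,r\nabla\vp)$, bounded by $O(1)$ together with their derivatives, and H\"older continuous at scale $r$. Moreover $H^2=O(K^{-n}\wt)$.

The multipliers contribute two further kinds of terms to $\cQ_0$. Over $B(x,3a_0r)$, where $r^{-2}\ls\wt$, we get $r^{-2}$ times a smooth function of $(\tau_x,\vp,r\nabla\vp,r^2\nabla^2\vp)$ which vanishes to second order at the origin. Everywhere we get terms which are $O\big(r|b||\nabla\vp|+r|b|(1+\|\Phi\|)\wt\big)$. Finally, $\mu^{-1}\cQ_x$ vanishes to second order in $(\vp,r\nabla\vp)$, while $\cQ_f$ and its derivative are $O\big(r(1+\|\Phi\|)^2\big)$ because $\int_S\wt\ls1$.

Since $r^2\wt\ls1$ and $r\le\ga^2$, each of these terms satisfies the stated bounds.
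\end{proof}

\begin{pro}\label{pro solve}
Let $\Phi_0=(-E^+u_X,0,0)$. If $\|R\|\le\theta^2$, then the equation $\cN(\Phi)=R$ has exactly one solution in $\cO$, and
\[
\|\Phi-\Phi_0\|\ls\|R\|+\eta s_X .
\]
At every point of $\cO$ the operator $D\cN$ is symmetric and invertible, and its inverse has norm $\ls1$.
\end{pro}

\begin{proof}
On $\cO$ we have $\|\cD^{-1}D\cQ\|\ls\theta^{1/2}$. This gives uniqueness and invertibility. Next, $\|\Phi_0\|\ls1$ and $|\Phi_0|\ls s_X$. We have $\cN_x(0)=0$. Also $\cN_f(0)=O(rK^n)$, because $\int_\Si f=0$ and the first order contributions of the two sheets cancel. By \eqref{eq u} and Lemmas \ref{lem initial} and \ref{lem nonlinear},
\[
\|\cN(\Phi_0)\|\ls s_X/K+K^{-n}+s_X^2\ls\eta s_X .
\]
So $\Phi\mapsto\Phi-\cD^{-1}(\cN(\Phi)-R)$ is a contraction of a ball of radius $O(\|R\|+\eta s_X)$ about $\Phi_0$. This ball lies in $\cO$.
\end{proof}

Let $\Phi_X=(\vp,\tau,b)$ be the solution for $R=0$, and let $\Si_X=S_X[\vp]$. Then
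\begin{equation}\label{eq constrained}
\int_{\Si_X}F_x=0\quad(x\in X),\qquad\int_{\Si_X}f=0,
\end{equation}
and $\Si_X$ is minimal for the metric $w_X^{2/n}g$, where
\[
w_X=1+\sum_{x\in X}\tau_x\cdot F_x+r\,b\cdot f .
\]
In particular $\Si_X$ is smooth and $\cL(\Phi_X)=r^{-2}\cH^n(\Si_X)$. By uniqueness and the implicit function theorem, $\Si_X$, $\tau$ and $b$ depend smoothly on $X$ and on the base. For $\psi\in C^1(M)$,
\begin{equation}\label{eq twice}
\int_{\Si_X}\psi=2\int_\Si\psi+O(r\|\psi\|_{C^1}).
\end{equation}

\subsection{The cost of one neck}

\begin{pro}\label{pro insert}
There is a number $c_K=O(K^n)$, depending only on $n$ and $K$, such that the function
\[
\cE(X)=\frac{\cH^n(\Si_X)}{2r^2\mu}-c_K|X|
\]
has the following property. If $x\notin X$, and both $X$ and $X'=X\cup\{x\}$ are tame, then
\[
\cE(X')-\cE(X)=-u_X(x)+O(\theta s_X).
\]
\end{pro}

\begin{proof}
Primes will refer to $X'$. Write $\Phi_X=(\vp,\tau,b)$, $s=s_X$, $k=k_x$, $D=r+d_x$ and $\hat k=\mu(\rho+d_x)^{2-n}$. We build an approximate solution on $S'$ from the exact solution on $S$, and we follow the value of $\cL$. By Lemma \ref{lem weights}(i),
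\begin{equation}\label{eq khat}
\int_{B(x,\eta)}\hat k\,\wt'\ls\mu\eta^{1/2},\qquad\int_\Si\hat k\,\wt'\ls\mu .
\end{equation}
Also $\hat k\ls\ga$ everywhere, and $\hat k\ls r^{1/2}$ outside $B(x,\eta/4)$.

\medskip
\textbf{Step 1.} We first subtract the tail of the new neck. Let $\Psi_t=(\vp-tk,\tau,b)$ on $S$, for $0\le t\le1$. The proof of Lemma \ref{lem nonlinear} remains valid on $S$ with the larger weight $\wt'$, and for this weight $\|\Psi_t\|\ls1$. On $\Si$ we have $-\Delta k=m_x+O(\hat k)$. We compare $\Delta_S$ with $\Delta$ as in Lemma \ref{lem initial} and integrate \eqref{eq pointwise}. This gives
\begin{equation}\label{eq step1}
\begin{gathered}
\cN_0(\Psi_t)=-t\,m_x+O\big(\hat k\wt'+r\mu(\rho+d_x)^{-n}\big),\\
\cN_y(\Psi_t)=O(\mu\hat k(y))\quad(y\in X),\qquad\cN_f(\Psi_t)=O(\mu).
\end{gathered}
\end{equation}
There are two sheets, so \eqref{eq khat} yields
\begin{equation}\label{eq energy1}
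\cL(\Psi_1)-\cL(\Phi_X)=-\int_0^1\!\!\int_S\cN_0(\Psi_t)\,k\;dt=\int_\Si m_xk+O(\mu\theta\ga).
\end{equation}

\textbf{Step 2.} We now put in the neck. Over $B(x,\rho/2)$, $S$ consists of the two level sets $z=\pm r$. There $S[\vp]$ is a graph of small slope which is minimal for $(1+rb\cdot f)^{2/n}g$, and $|\vp|\ls s$. Interior estimates give
\begin{equation}\label{eq interior}
|\nabla^j\vp|\ls s\rho^{-j}\qquad\text{over }B:=B(x,2\rho/5),\quad j\le3 .
\end{equation}
The function $k$ satisfies the same bounds.

Outside $B(x,\rho/3)$ the hypersurfaces $S$ and $S'$ coincide. Over $B\setminus B(x,2a_0r)$ we identify them by vertical projection. Let $\zeta=1-\chi(d_x/(20a_0r))$. For $0\le t\le1$ we compare the graphs $S[t\vp-k]$ and $S'[t\zeta\vp-k]$, with the multiplier $b$ and with $\tau_x=0$. We claim that over $B$
\begin{equation}\label{eq step2}
\cN_0'(t\zeta\vp-k)-\cN_0(t\vp-k)=m_x+O(e),\qquad e=s\,r^{n-1}D^{-n-1}+K^{-n}\mu D^{-n}.
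\end{equation}
Over $B(x,7a_0r)$ this means that each of the two terms is $O(sr^{-2})$, which is clear.

Elsewhere, by \eqref{eq flat}, we may compute in Euclidean space. The term $H'/r$ gives $m_x$, as in Lemma \ref{lem initial}. Put $\psi=t\vp-k$, and let $A$ and $\nu'$ be the second fundamental form and the horizontal part of the normal of $S'$. By \eqref{eq EL}, the other terms in which the two expressions differ are bounded by
\begin{gather*}
|\nu'|^2|\nabla^2\psi|+|\nu'||A||\nabla\psi|+|A|^2|\psi|\\
{}+r|A|\big(|\psi||\nabla^2\psi|+|\nabla\psi|^2\big)+r|\nabla A||\psi||\nabla\psi| .
\end{gather*}
By \eqref{eq decay} and \eqref{eq interior} this is $O(e)$. So is the error made by exchanging the area elements of $S$ and $S'$. This proves \eqref{eq step2}. Note that $e\ls s\wt'$ and $\int_Be\ls s\mu$.

Let $J(t)$ be $r^{-2}$ times the difference of the weighted areas of $S'[t\zeta\vp-k]$ and $S[t\vp-k]$ over $B$. The two graphs agree near $\del B$, so the first variation has no boundary term. With $\vp_\pm$ denoting $\vp$ on the two sheets, \eqref{eq step2} gives
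\[
J(1)-J(0)=\int_\Si m_x(\vp_++\vp_-)+O(s^2\mu).
\]
On the support of $\chi_x$ we have $\vp_\pm=-u_X+O(\eta s)$ and $Pu_X=O(1)$. So, by \eqref{eq mean value}, the right-hand side is $-2\mu u_X(x)+O(\mu\eta s)$.

Up to $O(\mu rK^{n+1})$, both $J(0)$ and $\int m_xk$ may be replaced by their Euclidean values. By scaling, the sum of these values is $2\mu c_K$, where $c_K=O(K^n)$ depends only on $n$ and $K$. Let $\Psi'$ be the triple $(\zeta\vp-k,\tau,b)$ on $S'$, with $\tau_x=0$. Since $\cL'(\Psi')-\cL(\Psi_1)=J(1)$, we conclude from \eqref{eq energy1} that
\begin{equation}\label{eq energy2}
\cL'(\Psi')-\cL(\Phi_X)=2\mu\big(c_K-u_X(x)+O(\theta s)\big).
\end{equation}

\textbf{Step 3.} It remains to pass from $\Psi'$ to the exact solution. We have $\|\Psi'\|\ls1$ and $|\Psi'|\ls s$, so $\Psi'\in\cO'$. Let $R=\cN'(\Psi')$. Then $R_x=0$, and the other components are bounded by \eqref{eq step1} and \eqref{eq step2}, with $R_f=O(\mu)$.

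Let $R^1$ be obtained by multiplying $R_0$ and the $R_y$ by $\chi(d_x/\eta)$ and dropping $R_f$. Let $R^2=R-R^1$. By \eqref{eq khat},
\[
\|R^1\|\ls s,\qquad\|R^1\|_1\ls\mu\eta^{1/2},\qquad\|R^2\|\ls r^{1/2},\qquad\|R^2\|_1\ls\mu .
\]
By Proposition \ref{pro solve}, the solutions of $\cN'=tR$, $0\le t\le1$, form a path from $\Phi_{X'}$ to $\Psi'$. Along it, the derivative of $\cL'$ is $t\langle R,(D\cN')^{-1}R\rangle$. We expand this, and use symmetry to let the inverse act on $R^2$ in the mixed terms. We find
\[
|\cL'(\Psi')-\cL'(\Phi_{X'})|\ls\|R^1\|_1\|R^1\|+\big(\|R^1\|_1+\|R^2\|_1\big)\|R^2\|\ls\mu\theta s .
\]
Together with \eqref{eq energy2}, this proves the proposition.
\end{proof}

\subsection{Almost maximizing configurations}
For a configuration $X$ let
\[
\cW(X)=2\mu\sum_{\{x,y\}\subset X,\ x\ne y}k_y(x)-\frac{2\mu|X|}{n-2}+\frac1{n-2}\int_\Si V .
\]
From the definition, and from \eqref{eq mean value},
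\begin{equation}\label{eq W}
\cW(X\cup\{x\})-\cW(X)=2\mu U_X(x),\qquad\cW(X)=\int_\Si U_X\,PU_X+O(\ga\mu|X|).
\end{equation}
In particular, $\|U_X\|_\infty\ls\ga$ implies $|\cW(X)|\ls\ga$. We will maximize $\cE$ over the set $\cA$ of all configurations, of any cardinality, which satisfy
\begin{equation}\label{eq A}
d(x,y)\ge\rho\quad(x\ne y\in X),\qquad U_X\le\eta,\qquad\cW(X)\le\eta^{6n^2}.
\end{equation}

\begin{lem}\label{lem A}
$\cA$ is compact and non-empty. Every $X\in\cA$ is tame and satisfies
\begin{equation}\label{eq weak}
-\inf U_X\ls\eta^n,\qquad\int_\Si|U_X|+\mu\sum_{x\in X}|U_X(x)|\ls\eta^n .
\end{equation}
\end{lem}

\begin{proof}
Compactness is clear. Let $X$ minimize $\cW$ among all sets with mutual distances at least $\rho$. By \eqref{eq W}, $U_X\le0$ on $X$, and $U_X\ge0$ at distance at least $\rho$ from $X$. Lemma \ref{lem max} with $\de=1$ gives $U_X\ls1$. Then Lemma \ref{lem average} gives $-U_X\ls t_1^{1/2}$, and Lemma \ref{lem max} gives $\|U_X\|_\infty\ls\ga$. Hence $X\in\cA$.

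Now let $X\in\cA$ be arbitrary. By \eqref{eq number}, \eqref{eq W} and (B2), $\|U_X\|_{L^2}\ls\eta^{3n^2}$. Then \eqref{eq average} with $t=\eta^{2n}$ gives the first bound in \eqref{eq weak}, so $X$ is tame. The second bound follows from the first and from
\[
\mu\sum_{x\in X}U_X(x)=\cW(X)+\int_\Si VU_X+O(\rho^2).\qedhere
\]
\end{proof}

\begin{pro}\label{pro max}
Let $0\le\kappa\le\theta^{1/2}\ga$, and let $X\in\cA$ satisfy $\cE(X)\ge\max_\cA\cE-\kappa$. Let $3\rho_1$ be the smaller of $K\rho$ and the least distance between points of $X$, and let $\Omega=\{y\in\Si:d(y,X)\ge\rho_1\}$. Then
\[
\|U_X\|_\infty\ls\ga,\qquad\mu\rho_1^{2-n}\ls\kappa+\theta\ga,\qquad|U_X|\ls\kappa+\theta\ga\ \text{ on }X\cup\Omega .
\]
In particular $\rho_1\ge\rho$, and all three inequalities in \eqref{eq A} are strict.
\end{pro}

\begin{proof}
Write $U=U_X$, $s=s_X$ and $\de=\kappa+\theta s$. Whenever a point $x\in X$ has been chosen, we put $Y=X\setminus\{x\}$. Adding or removing one point changes the potential by $O(\ga)$. So all configurations below are tame, and $s_Y\ls s$.

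\medskip
\textbf{Step 1.} We show that $U\le\eta/2$. Otherwise, by Lemma \ref{lem max} and \eqref{eq weak}, there is $x\in X$ with $\eta\ls U(x)$. Removing $x$ lowers both $U$ and $\cW$, so $Y\in\cA$. Split the integral which defines $T_YU_Y$ at distance $\eta$ from the pole. Lemma \ref{lem weights}(i) and \eqref{eq weak} give
\[
\|T_YU_Y\|_\infty\ls\eta\cdot\eta^{1/2}+\eta^{2-n}\eta^n .
\]
By \eqref{eq u-U} and Proposition \ref{pro insert}, $\cE(Y)-\cE(X)=U(x)+O(\theta\eta)>\kappa$. This is a contradiction. From now on, adding one point cannot violate the second condition in \eqref{eq A}.

\medskip
\textbf{Step 2.} We move one point a short distance. Let $x\in X$, and let $x'\in B(x,2\ell)$ satisfy $d(x',Y)\ge\rho$. We claim that $U(x)\le U_Y(x')+O(\de)$. We may assume $U_Y(x')\le U(x)$. Then $Y\cup\{x'\}\in\cA$ by \eqref{eq W}, and so
\[
\kappa\ge\cE(Y\cup\{x'\})-\cE(X)=u_Y(x)-u_Y(x')+O(\theta s)=U(x)-U_Y(x')+O(\theta s).
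\]
The last equality uses the first bound in \eqref{eq u-U}. This proves the claim.

Combining the claim with Lemma \ref{lem average} for $Y$, we get for every $y\in B(x,\ell)$
\[
U(x)\le U_Y(y)-\frac12\sum_{y'\in Y\cap B(y,ct_1)}k_{y'}(y)+O(\de).
\]
Taking $y=x$ shows that $\mu\rho_1^{2-n}\ls\de$; this is trivial if $3\rho_1=K\rho$. Dropping the sum gives
\begin{equation}\label{eq local inf}
U(x)\le\inf_{B(x,\ell)}U_Y+O(\de)\le\inf_{B(x,\ell)}U+O(\de).
\end{equation}

\textbf{Step 3.} We show that
\begin{equation}\label{eq close}
\|u_X-U\|_\infty\ls\de,\qquad\|u_Y-U_Y\|_\infty\ls\de\quad\text{for every }x\in X .
\end{equation}
On $B(x,2\rho_1)$ we have $\Delta U_Y=O(1)$. So \eqref{eq local inf} and Harnack's inequality give
\begin{equation}\label{eq in ball}
U\le U(x)+k_x+O(\de)\qquad\text{on }\overline B(x,\rho_1).
\end{equation}
Outside $B(x,\rho_1)$ we have $k_x\ls\mu\rho_1^{2-n}\ls\de$.

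Let $y\in\Omega$, and consider $U-d_y^2/(10n\La)$ on $\Omega\cap\overline B(y,\ell/4)$. It is strictly subharmonic, since $\Delta U\ge V/2$ on $\Omega$. Its maximum is not attained on $\del B(y,\ell/4)$, since $|U|<2\eta$ and $\ell^2=\eta^{1/2}$. So it is attained on $\del B(x,\rho_1)$ for some $x\in X\cap B(y,\ell/2)$. By \eqref{eq in ball},
\begin{equation}\label{eq bulk}
U(y)\le U(x)+O(\de).
\end{equation}
With \eqref{eq local inf}, this shows that $U(y)\le\inf_{B(y,\ell/2)}U+O(\de)$ for all $y\in X\cup\Omega$.

Let $\bar U$ be a mollification at scale $\ell/8$ of the function $y\mapsto\inf_{B(y,\ell/4)}U$. Then $\inf_{B(y,\ell/2)}U\le\bar U(y)\le U(y)$. Hence $U-\bar U$ and $U_Y-\bar U$ are $O(\de)$ on $X\cup\Omega$. The complement of $\Omega$ has measure $\ls r^2K^{2n}$. By items (ii) and (iii) of Lemma \ref{lem T}, $T_XU$ and $T_YU_Y$ are $O(\de)$. Now \eqref{eq u-U} gives \eqref{eq close}.

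\medskip
\textbf{Step 4.} We remove or add one point. If $x\in X$ and $U(x)>0$, then $Y\in\cA$. Proposition \ref{pro insert} and \eqref{eq close} then give $U(x)\ls\de$. If $d(x',X)\ge\rho$ and $U(x')<0$, then $X\cup\{x'\}\in\cA$, and in the same way $-U(x')\ls\de$. By Lemma \ref{lem average}, $-U\ls\de$ everywhere.

With \eqref{eq bulk} and \eqref{eq in ball} we obtain $|U|\ls\de$ on $X\cup\Omega$, and $s\ls\ga+\kappa+\theta s$. Hence $s\ls\ga$ and $\de\ls\kappa+\theta\ga$. This proves the three estimates. The last statement follows from them, since $\mu\rho^{2-n}=q\ga$ and $\ga\le\eta^{7n^2}$.
\end{proof}

\begin{cor}\label{cor add}
Let $X$ maximize $\cE$ on $\cA$, and let $\Omega$ be as in Proposition \ref{pro max}. Let $x_1,\dots,x_I\in\Omega$, $I\le\La$, be at mutual distance at least $K\rho$. Then $X'=X\cup\{x_1,\dots,x_I\}$ belongs to $\cA$, and
\[
\cE(X')\ge\max_\cA\cE-\tfrac12\theta^{1/2}\ga .
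\]
\end{cor}

\begin{proof}
Let $X_i=X\cup\{x_1,\dots,x_i\}$. By Proposition \ref{pro max} with $\kappa=0$ we have $\|U_{X_i}\|_\infty\ls\ga$, so $X_i\in\cA$. Outside $B(x_j,\rho_1)$ we have $k_{x_j}\ls\theta\ga$. Therefore $|U_{X_i}|\ls\theta\ga$ on $X'$ and at distance at least $\rho_1$ from $X'$. By Lemma \ref{lem T}(iii) and \eqref{eq u-U}, $|u_{X_i}(x_{i+1})|\ls\theta\ga$. We apply Proposition \ref{pro insert} $I$ times.
\end{proof}

\section{Proof of Theorem \ref{thm precise}}

\subsection{Doubling twice}
Let $g$ and $\Si$ be as in Theorem \ref{thm precise}. With $J=0$, they form a $\La_0$-base for some $\La_0$; here (B3) holds because $g$ is bumpy. We apply Section 3 with a small $r=r_1$. Objects belonging to this first doubling carry the index $1$, and its configurations are denoted by $Y$. For a tame $Y$ put
\[
g_Y=w_Y^{2/n}g,\qquad f_Y=\big(F^1_x/w_Y\big)_{x\in Y}.
\]

\begin{lem}\label{lem second base}
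There is $C_1=C_1(n)\ge n+2$ such that, for all small $r_1$ and all tame $Y$, the triple $(g_Y,\Si_Y,f_Y)$ is a $\La$-base with $\La=r_1^{-C_1}$.
\end{lem}

\begin{proof}
$\Si_Y$ is minimal for $g_Y$. The area element of $g_Y$ is $w_Y$ times that of $g$, so $f_Y$ has integral zero by \eqref{eq constrained}. We have $J=n|Y|\ls r_1^{2-n}$. At scale $r_1$ the metric $g_Y$ is close to $g$ in each $C^j$ norm, and $\Si_Y$ is a graph over $S_Y$ which is small in $C^{2,1/2}$. Elliptic regularity bounds its higher derivatives at that scale. This gives (B1).

Outside the supports of the $F^1_x$ we have $g_Y=g$, and $\Ric_g$ is positive near $\Si$. Inside them, $\Si_Y$ is close to a fixed compact part of a catenoid of size $r_1$. There $|A|^2\ge c(n)r_1^{-2}$, while $\Ric_{g_Y}=o(r_1^{-2})$. This gives (B2).

The operator $\cB$ of this triple is the Hessian at the origin of the function
\[
(v,b)\mapsto\int_{\operatorname{graph}v}(1+b\cdot f_Y)\,d\cH^n_{g_Y}.
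\]
This is the function $r_1^2\cL$ near its critical point $\Phi_Y$, written in another chart. So $\cB$ is obtained from $D\cN(\Phi_Y)$ by composing on both sides with multiplication operators. These operators and their inverses are bounded by powers of $r_1^{-1}$ in the norms of Section 3. An eigenvector of $\cB$ with eigenvalue $\lambda$ therefore gives $\Psi\ne0$ with $\|D\cN(\Phi_Y)\Psi\|\le r_1^{-C}|\lambda|\,\|\Psi\|$. By Proposition \ref{pro solve}, $|\lambda|\ge r_1^{C+1}$. This gives (B3).
\end{proof}

We apply Section 3 again, to each base $(g_Y,\Si_Y,f_Y)$, with
\[
r=r_2=\La^{-1/\de_0}.
\]
Objects belonging to this second doubling carry the index $2$ or the index $Y$. We obtain hypersurfaces $\Si_{Y,X}$, for $X\subset\Si_Y$ tame, and functions $\cE_Y$ on compact sets $\cA_Y$. By \eqref{eq constrained}, each $F^1_x$ has integral zero over $\Si_{Y,X}$ with respect to $g$. So $\Si_{Y,X}$ has the same area for $g$ and for $g_Y$. We put
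\[
\bA(Y,X)=2r_2^2\mu_2\,\cE_Y(X)=\cH^n_g(\Si_{Y,X})-2r_2^2\mu_2c_{K_2}|X| .
\]
By \eqref{eq twice} and \eqref{eq number},
\begin{equation}\label{eq two levels}
|\bA(Y,X)-2\cH^n_g(\Si_Y)|\le r_2^{1/2}\le r_1^{n+2}.
\end{equation}

Let $N_1$ be the cardinality of a maximizer of $\cE_1$ on $\cA_1$. By \eqref{eq number}, $qr_1^{n-2}N_1\to\int_\Si V>0$ as $r_1\to0$. The set
\[
\cK=\{(Y,X):Y\in\cA_1,\ |Y|=N_1,\ X\in\cA_Y\}
\]
is compact. Let $(Y_*,X_*)$ be a point where $\bA$ attains its maximum $\bA_*$ on $\cK$, and let $N_2=|X_*|$. Let $\cZ$ be the set of pairs $(Y,X)$ of tame configurations with $|Y|=N_1$ and $|X|=N_2$. It is a manifold of dimension $n(N_1+N_2)$, and $\bA$ is smooth on it. For $\kappa\le\theta_2^{1/2}\ga_2$ we put
\[
\cY_\kappa=\{\mathbf z\in\cK\cap\cZ:\bA(\mathbf z)\ge\bA_*-2r_2^2\mu_2\kappa\}.
\]

\begin{lem}\label{lem compact}
$\cY_\kappa$ is a compact subset of the interior of $\cK\cap\cZ$.
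\end{lem}

\begin{proof}
Let $(Y,X)\in\cY_\kappa$. Then $\cE_Y(X)\ge\max_{\cA_Y}\cE_Y-\kappa$. By \eqref{eq two levels} and the choice of $N_1$,
\[
\max_{\cA_1}\cE_1-\cE_1(Y)\le\frac{r_1^{n+2}}{r_1^2\mu_1}\le\theta_1^{1/2}\ga_1 .
\]
So Proposition \ref{pro max} applies at both levels, and all the inequalities which define $\cK$ are strict at $(Y,X)$.
\end{proof}

\subsection{The critical points of the reduced area}

\begin{lem}\label{lem critical}
If $\mathbf z\in\cZ$ is a critical point of $\bA$, then $\Si_{\mathbf z}$ is minimal for $g$, and $\mathbf z$ is non-degenerate. Distinct points of $\cZ$ give distinct hypersurfaces.
\end{lem}

\begin{proof}
Let $\mathbf z=(Y,X)$. Let $\tau^1$ be the multiplier of the first doubling, and let $\tau^2,b$ be those of the second. Put
\[
\mathbf F_{\mathbf z}=\big((F^1_x)_{x\in Y},\ (w_YF^2_x)_{x\in X}\big),\qquad\mathbf t(\mathbf z)=(\tau^1+r_2b,\ \tau^2).
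\]
All integrals in this proof are taken with respect to $g$. By construction, $\Si_{\mathbf z}$ is a critical point of $\int(1+\mathbf t(\mathbf z)\cdot\mathbf F_{\mathbf z})$, and $\int_{\Si_{\mathbf z}}\mathbf F_{\mathbf z}=0$. In local frames, consider the square matrix
\[
\mathbf B=\int_{\Si_{\mathbf z}}\del_{\mathbf z}\mathbf F_{\mathbf z}.
\]
It is block triangular, because $F^1_x$ does not depend on $X$. By \eqref{eq F} and \eqref{eq twice}, its diagonal blocks are $-2r_1^{n-1}(\mathrm{Id}+o(1))$ for $x\in Y$ and $-r_2^{n-1}(\mathrm{Id}+o(1))$ for $x\in X$. Here $o(1)$ is uniform as $r_1\to0$. So $\mathbf B$ is invertible.

On $\cZ$, the function $\bA$ differs from $\int_{\Si_{\mathbf z}}(1+\mathbf t\cdot\mathbf F_{\mathbf z})$ by a constant. Hence
\[
d\bA=\mathbf t\cdot\mathbf B .
\]
Thus $\mathbf z$ is critical if and only if $\mathbf t(\mathbf z)=0$, and in that case $\Si_{\mathbf z}$ is minimal for $g$.

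Let $\dot{\mathbf z}$ lie in the kernel of the Hessian at such a point. Then the derivative of $\mathbf t$ along $\dot{\mathbf z}$ vanishes. Differentiating the equation $H+\del_\nu\log(1+\mathbf t\cdot\mathbf F_{\mathbf z})=0$, we see that the normal velocity of $\Si_{\mathbf z}$ along $\dot{\mathbf z}$ is a Jacobi field. It vanishes since $g$ is bumpy. Differentiating $\int_{\Si_{\mathbf z}}\mathbf F_{\mathbf z}=0$ now gives $\mathbf B\dot{\mathbf z}=0$, so $\dot{\mathbf z}=0$.

Finally, suppose that $\Si_{Y,X}=\Si_{Y',X'}$. Then $S_Y$ and $S_{Y'}$ are at Hausdorff distance $o(r_1)$. The projection of $S_Y$ to $\Si$ is the complement of the balls $B(x,a_0r_1)$, $x\in Y$. So each $x\in Y$ lies within $o(r_1)$ of a point $x'\in Y'$. Both are zeros of the vector field $y\mapsto\int_{\Si_{Y,X}}F^1_y$. By \eqref{eq F}, the derivative of this field is close to $-2r_1^{n-1}\mathrm{Id}$ on a ball of radius $c(n)r_1$ about $x$. Hence $x=x'$, and $Y=Y'$. The same argument on $\Si_Y$ then gives $X=X'$.
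\end{proof}

\subsection{The homology of the superlevel set}

\begin{pro}\label{pro homology}
Let $I=\lfloor N_1/2\rfloor$ and $\frac12\theta_2^{1/2}\ga_2\le\kappa\le\theta_2^{1/2}\ga_2$. Then $\dim H_I(\cY_\kappa;\Z_2)$ is at least the number of partitions of $I$ into parts of size at least $2$.
\end{pro}

\begin{proof}
To each such partition $\lambda=(\lambda_1,\dots,\lambda_j)$ we attach a linear functional on $H_I(\cZ;\Z_2)$ and an $I$-dimensional torus in $\cY_\kappa$. We then show that the two families are dual to each other.

\medskip
\textbf{Step 1.} For $x\in Y$, let $W_x\subset\Si_Y$ be the \emph{waist} of the neck at $x$, that is, the image of the sphere $\cC\cap\{z=0\}$ under the graph map. The waists are disjoint hypersurfaces of $\Si_Y$ and depend smoothly on $Y$.

Let $C_\lambda$ be the set of triples $(Y,X,T)$ with the following properties: $(Y,X)\in\cZ$; $T\subset X$ consists of $I$ points, each of which lies on a waist; and the non-zero numbers $|T\cap W_x|$, $x\in Y$, form the partition $\lambda$. This is a closed submanifold of codimension $I$ in a finite cover of $\cZ$. So $C_\lambda\to\cZ$ is a proper immersion. The mod $2$ intersection number with $C_\lambda$ is therefore a linear functional on $H_I(\cZ;\Z_2)$.

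\medskip
\textbf{Step 2.} Since $j+I\le N_1$, we can choose distinct points $y_1,\dots,y_j,y'_1,\dots,y'_I$ of $Y_*$. We choose loops $\beta_1,\dots,\beta_I$ in $\Si_{Y_*}$ as follows. The loop $\beta_i$ goes down through the neck at $y'_i$ and comes back up through the neck at one of $y_1,\dots,y_j$. It crosses no other waist. Exactly $\lambda_l$ of the loops use the neck at $y_l$.

We now deform the loops by homotopies, which do not change their mod $2$ intersection numbers with the waists. First we make them geodesic polygons with at most $\La^C$ short sides. Move each vertex, independently and uniformly at random, in a ball of radius $\La^{-C}$. Two sides belonging to different loops then come within distance $t$ of each other with probability $\ls t^{n-2}$. Since $n\ge3$, we can arrange that different loops are at distance at least $r_2^{1/2}$ and miss $X_*$.

Let $\rho_1$ and $\Omega$ be given by Proposition \ref{pro max} for $X_*$, which maximizes $\cE_{Y_*}$. We push the loops radially out of the disjoint balls $B(x,\rho_1)$, $x\in X_*$. They now lie in $\Omega$, and are still at mutual distance at least $K_2\rho_2=K_2^2r_2$. By Corollary \ref{cor add}, the map
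\[
\mathbb T_\lambda:(S^1)^I\to\cZ,\qquad(s_1,\dots,s_I)\mapsto\big(Y_*,\ X_*\cup\{\beta_1(s_1),\dots,\beta_I(s_I)\}\big),
\]
takes its values in $\cY_\kappa$.

\medskip
\textbf{Step 3.} We compute the intersection number of $\mathbb T_\lambda$ with $C_{\lambda'}$. After a small perturbation in $\cZ$, the points of $X_*$ lie on no waist, and the loops are smooth and transverse to the waists. Then $\mathbb T_\lambda$ is transverse to $C_{\lambda'}$, and at each intersection $T$ consists of the $I$ moving points. The number of intersections is
\[
\sum_{\pi}\ \prod_{i=1}^I\#\,\beta_i^{-1}(W_{\pi(i)}),
\]
where $\pi$ runs over the maps $\{1,\dots,I\}\to Y_*$ whose non-empty fibres have the sizes given by $\lambda'$.

A product is odd exactly when each $\pi(i)$ is one of the two necks used by $\beta_i$. If $\pi(i)=y'_i$ for such a map, then the fibre over $y'_i$ has one element, which $\lambda'$ does not allow. Only the map with values in $\{y_1,\dots,y_j\}$ remains, and its fibres have the sizes given by $\lambda$. So the intersection number is odd if and only if $\lambda'=\lambda$. The classes $[\mathbb T_\lambda]$ are therefore independent in $H_I(\cZ;\Z_2)$, and hence in $H_I(\cY_\kappa;\Z_2)$.
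\end{proof}

\begin{proof}[Proof of Theorem \ref{thm precise}]
Choose $\kappa$ as in Proposition \ref{pro homology} so that the level which defines $\cY_\kappa$ is a regular value of $\bA$. By Lemmas \ref{lem compact} and \ref{lem critical}, $\cY_\kappa$ is a compact superlevel set of a Morse function. So it contains at least $\dim H_I(\cY_\kappa;\Z_2)$ critical points.

When $I>9$, every subset of $\{2,\dots,\lfloor\sqrt I\rfloor\}$ can be completed to a partition of $I$ by one part larger than $\sqrt I$. By Proposition \ref{pro homology} and Lemma \ref{lem critical}, we obtain at least
\[
2^{\sqrt I-2}\ \ge\ \exp\big(r_1^{-1/3}\big)
\]
distinct minimal hypersurfaces $\Si_{\mathbf z}$ in $(M,g)$, for every sufficiently small $r_1$. Here we used that $N_1$ is comparable to $r_1^{2-n}\ge r_1^{-1}$.

These hypersurfaces are closed, connected and embedded, and each bounds a region. They are all diffeomorphic, since each is obtained from $\Si$ by doubling first with $N_1$ necks and then with $N_2$ necks. By construction they converge to $\Si$ with multiplicity four as $r_1\to0$.

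It remains to bound the index. The area of $\Si_{\mathbf z}$ is bounded, and $|A|\le r_2^{-2}$. We cover $\Si_{\mathbf z}$ by at most $Cr_2^{-3n}$ intrinsic balls of radius $r_2^3$ with bounded overlap. If $v\neq0$ has mean zero on each ball, the Poincar\'e inequality gives
\[
\int|\nabla v|^2\ge c\,r_2^{-6}\int v^2>\int\big(|A|^2+\Ric(\nu,\nu)\big)v^2 .
\]
Hence $\Ind(\Si_{\mathbf z})\le r_2^{-4n}=r_1^{-C_2}$, where $C_2=4nC_1/\de_0$ depends only on $n$. Given a large $p$, we take $r_1=p^{-1/C_2}$. The theorem follows with $\alpha=1/(3C_2)$.
\end{proof}

\begin{thebibliography}{MMN}
\bibitem[Alm]{Alm} F. J. Almgren, \emph{The theory of varifolds}, mimeographed notes, Princeton, 1965.
\bibitem[Bar]{Bar} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).
\bibitem[CM]{CM} O. Chodosh and C. Mantoulidis, \emph{Minimal surfaces and the Allen--Cahn equation on 3-manifolds: index, multiplicity, and curvature estimates}, Ann. of Math. 191 (2020).
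\bibitem[CS]{CS} A. C.-P. Chu and D. Stern, \emph{Minimal surface doublings and electrostatics for Schr\"odinger operators}, arXiv:2509.18630.
\bibitem[Dey]{Dey} A. Dey, \emph{A comparison of the Almgren--Pitts and the Allen--Cahn min-max theory}, Geom. Funct. Anal. 32 (2022).
\bibitem[FP]{FP} S. Fakhi and F. Pacard, \emph{Existence result for minimal hypersurfaces with a non-zero finite number of planar ends}, Manuscripta Math. 103 (2000).
\bibitem[Fra]{Fra} T. Frankel, \emph{On the fundamental group of a compact minimal submanifold}, Ann. of Math. 83 (1966).
\bibitem[GG]{GG} P. Gaspar and M. A. M. Guaraco, \emph{The Allen--Cahn equation on closed manifolds}, Calc. Var. Partial Differential Equations 57 (2018).
\bibitem[Gua]{Gua} M. A. M. Guaraco, \emph{Min-max for phase transitions and the existence of embedded minimal hypersurfaces}, J. Differential Geom. 108 (2018).
\bibitem[Kap]{Kap} N. Kapouleas, \emph{Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I}, J. Differential Geom. 106 (2017).
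\bibitem[KM1]{KM1} N. Kapouleas and P. McGrath, \emph{Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers}, Camb. J. Math. 11 (2023).
\bibitem[KM2]{KM2} N. Kapouleas and P. McGrath, \emph{New minimal surface doublings of the Clifford torus and contributions to questions of Yau}, arXiv:2411.00613.
\bibitem[KY]{KY} N. Kapouleas and S.-D. Yang, \emph{Minimal surfaces in the three-sphere by doubling the Clifford torus}, Amer. J. Math. 132 (2010).
\bibitem[KZ]{KZ} N. Kapouleas and J. Zou, \emph{Minimal hypersurfaces in $\mathbb S^4(1)$ by doubling the equatorial $\mathbb S^3$}, arXiv:2405.18283.
\bibitem[LMN]{LMN} Y. Liokumovich, F. C. Marques and A. Neves, \emph{Weyl law for the volume spectrum}, Ann. of Math. 187 (2018).
\bibitem[LRY]{LRY} E. H. Lieb, N. Rougerie and J. Yngvason, \emph{Local incompressibility estimates for the Laughlin phase}, Comm. Math. Phys. 365 (2019).
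\bibitem[MMN]{MMN} F. C. Marques, R. Montezuma and A. Neves, \emph{Morse inequalities for the area functional}, J. Differential Geom. 124 (2023).
\bibitem[MN1]{MN1} F. C. Marques and A. Neves, \emph{Existence of infinitely many minimal hypersurfaces in positive Ricci curvature}, Invent. Math. 209 (2017).
\bibitem[MN2]{MN2} F. C. Marques and A. Neves, \emph{Morse index of multiplicity one min-max minimal hypersurfaces and topology}, Adv. Math. 378 (2021).
\bibitem[Pit]{Pit} J. T. Pitts, \emph{Existence and regularity of minimal surfaces on Riemannian manifolds}, Princeton University Press, 1981.
\bibitem[PR]{PR} F. Pacard and M. Ritor\'e, \emph{From constant mean curvature hypersurfaces to the gradient theory of phase transitions}, J. Differential Geom. 64 (2003).
\bibitem[Sha]{Sha} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).
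\bibitem[Son]{Son} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).
\bibitem[SS]{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. 34 (1981).
\bibitem[Whi]{Whi} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\bibitem[Wiy]{Wiy} D. Wiygul, \emph{Minimal surfaces in the 3-sphere by stacking Clifford tori}, J. Differential Geom. 114 (2020).
\bibitem[Zho]{Zho} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).
\end{thebibliography}

\end{document}
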